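# Beyond Divide and Conquer for the Traveling Salesman Problem: Time $3.94^n$ and Polynomial Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given $n$ cities and a weight for every ordered pair of them, the Traveling Salesman Problem (TSP) asks for a cheapest tour through all cities. For arbitrary weights, the fastest known polynomial-space algorithm has been the divide-and-conquer algorithm of [Gurevich and Shelah, *SIAM J. Comput. 1987*], which takes time $4^{n+o(n)}$. We give a deterministic polynomial-space algorithm with running time $O^*(3.94^n)$. It handles asymmetric instances, and it only adds and compares weights. The same bounds hold for Minimum Latency and for Weighted Set Cover with $n$ elements and polynomially many sets.

Our starting point is the mechanism behind the meta-theorem for treedepth of [Bergougnoux, Chekan and Stamoulis, *SODA 2026*]: inclusion-exclusion, together with one global count, turns a join of arbitrarily many partial solutions into a product. This mechanism counts solutions in small space, but it does not optimize large weights. We use the counts to prune a recursion that does. To make the pruning effective, we prove a container lemma that confines every short segment of the optimal tour to a list of polynomial size.

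## 1 Introduction

TSP can be solved in time $O^*(2^n)$ by the dynamic program of Bellman [4] and of Held and Karp [9], where $O^*$ hides factors polynomial in the input length. This algorithm stores an exponentially large table. Gurevich and Shelah [8] avoid the table by guessing the set of cities in the first half of the tour and recursing on both halves; see also [6]. Their algorithm needs only polynomial space, but its running time is $2^{n+n/2+n/4+\cdots}=4^n$, up to a quasi-polynomial factor.

Many trade-offs between these two algorithms are known. Those of Koivisto and Parviainen [13] were improved in 2026 by Ameli, Nederlof and Wang [2], by Dallant and Kozma [7], and by Andoni, Dallant, Kozma and Yu [3]. All of them need exponential space to get the base below $4$. As recorded in [3], the algorithm of Gurevich and Shelah remained the fastest one in polynomial space.

More is possible when the weights are integers of absolute value at most $W$. Inclusion-exclusion [10, 12], combined with the discrete Fourier transform [15], then gives time $O^*(2^nW)$ and polynomial space. This is of no help for general instances, whose weights may have $n$ or more bits. Woeginger [18] asked for time $O^*(2^n)$ and polynomial space without any restriction on the weights. Even the following weaker question has been open:

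> Can TSP with arbitrary weights be solved in time $O^*((4-\varepsilon)^n)$ and polynomial space, for some constant $\varepsilon>0$?

We answer it positively.

**Slot partitions.** We work with an abstract problem in which tours no longer appear.

**Definition 1.** An instance of *Slot Partition* consists of positive integers $m$ and $s$, a universe $U$ of size $N=ms$, and a cost $c_i(X)$ for every *slot* $i\in[m]$ and every $s$-element set $X\subseteq U$. The costs are given by an oracle. The task is to partition $U$ into $s$-element sets $X_1,\dots,X_m$ minimizing $\sum_i c_i(X_i)$.

For example, suppose that we know every $(s+1)$-st city of an optimal tour. Each gap between two consecutive known cities is a slot, and $c_i(X)$ is the cost of a cheapest path that crosses the $i$-th gap through the cities of $X$. If $s$ is a large multiple of $\log n$, then guessing the known cities is cheap, while $2^{O(s)}$ is still polynomial in $n$.

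**Our results.** In the next statement, a *step* is a bit operation, an oracle call, or an addition or comparison of costs.

**Theorem 2.** *Let $s\ge 700$ be a multiple of $4$. Slot Partition can be solved deterministically in $2^{1.976N}\cdot 2^{O(m+s\log^2N)}$ steps, while storing $2^{13s/4}\cdot N^{O(1)}$ bits and $N^{O(1)}$ costs.*

From this we derive our main result.

**Theorem 3.** *There is a deterministic algorithm that solves asymmetric TSP on $n$ cities, with arbitrary integer weights encoded in binary, in time $O^*(3.94^n)$ and polynomial space.*

The weights may also depend on the position in the tour, which covers Minimum Latency. In Section 7 we obtain the same bounds for Weighted Set Cover. We do not reach the base $2$ that Woeginger asked for, and the polynomial bounding our space has a large degree.

**Algebraic transforms and related techniques.** Bergougnoux, Chekan and Stamoulis [5] obtain polynomial-space algorithms on elimination trees, generalizing an approach of Nederlof, Pilipczuk, Swennenhuis and Węgrzycki [16]. Their obstacle is a node with many children that must jointly use each vertex an exact number of times. They enforce only a lower bound at each vertex, by inclusion-exclusion, so that the children can be evaluated independently and multiplied. A global count then forces all the lower bounds to be tight.

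We use this idea with slots in the role of children. The resulting identity (Lemma 9) is classical, and it is of the same type as those in [6, 10, 12]. What differs is its purpose. We never pass a weight through the transform. We use it to compute which splits of the universe are likely for a random solution, and we recurse only on those.

Our container lemma (Lemma 8) uses the fingerprint argument of Kleitman and Winston [11]. It can also be read as the mistake bound of the halving algorithm in online learning; see [14].

**Comparison with subexponential algorithms.** Following the announced refutation of the Exponential Time Hypothesis [17], a recent preprint [1] sparsifies unweighted Hamiltonicity and solves it in subexponential time. Our question concerns large weights and polynomial space, and we use neither of these results.

**Organization of the paper.** Section 2 explains the algorithm informally, and Section 3 fixes notation. Section 4 introduces partial solutions and proves the container lemma. Section 5 develops the counting tools, which Section 6 combines into a proof of Theorem 2. Section 7 treats TSP and the other applications. We close with open questions in Section 8.

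## 2 Technical Overview

Let $Z=(Z_1,\dots,Z_m)$ be the optimal solution of a Slot Partition instance. In this section we ignore subexponential factors.

*Short lists suffice.* Suppose that for every slot $i$ we have a list of $2^{\kappa s}$ sets that contains $Z_i$, where $\kappa$ is a constant. At most $2^{\kappa N}$ partitions respect the lists, which amounts to $\kappa$ bits per element. The recursion of Gurevich and Shelah guesses one bit per element at each of its levels. So from some constant depth on, its guesses must be partly redundant.

Counting detects this redundancy. Inclusion-exclusion tells us how many list-respecting partitions agree with a given split. If many of them agree with the correct split, then few other splits are equally popular, and we recurse only on those. If few agree with it, then the correct subproblems have few solutions left, and the savings appear further down. For $\kappa=13/4$, this solves a universe of size $\sigma$ in time $2^{61\sigma/32}$ instead of $2^{2\sigma}$.

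*Short lists exist.* Consider $4r$ slots together with the $4rs$ elements that $Z$ assigns to them. For every choice of $r$ of these slots and $rs$ of these elements, take the optimal way to distribute the elements among the slots. This gives a family of about $\binom{4rs}{rs}\le 2^{13rs/4}$ partial solutions, and it contains the restriction of $Z$ to any $r$ of these slots.

We let the family vote, and list for each slot the sets that receive at least a $2^{-13s/4}$ fraction of the votes. If some $Z_i$ is missing from its list, we reveal it and discard all voters that do not contain it. This can happen fewer than $r$ times. The revealed sets form a *fingerprint*, which determines lists containing all the other sets of $Z$ on these slots.

*The fingerprint is free.* Guessing the fingerprint directly would cost more than the short lists save. However, divide and conquer already guesses a split of $U$ into two parts $A$ and $B$. We arrange for the fingerprint to lie in $A$, so that solving $A$ reveals it. We then compute the lists once, store them, and solve $B$ by the faster method. Making $A$ slightly smaller than $B$ balances the two running times.

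## 3 Preliminaries

Logarithms are binary, and $[m]=\{1,\dots,m\}$. Until the end of Section 6, we fix an instance of Slot Partition in which $s\ge700$ is a multiple of $4$. We put
$$\Lambda=2^{13s/4}.$$
The symbol $\Gamma$ stands for any factor of the form $2^{O(m+s\log^2N)}$. In particular, it absorbs $2^m$, $N^s$, $\Lambda$ and polynomials in $N$. We say that an algorithm uses *small space* if it stores $\Lambda\cdot N^{O(1)}$ bits and $N^{O(1)}$ costs.

The binomial theorem gives $\binom{4k}{k}(1/4)^k(3/4)^{3k}\le1$, so $\binom{4k}{k}\le(256/27)^k$. Moreover, $\log(256/27)<3.2452$, and $3.2452\,(s+1)\le 13s/4$ for $s\ge700$. Hence, for every positive integer $r$,
$$\binom{4r}{r}\binom{4rs}{rs}\le\Lambda^r. \tag{1}$$

We use inclusion-exclusion in the following form. For finite sets $T\subseteq S$,
$$\sum_{Y:\ T\subseteq Y\subseteq S}(-1)^{|S\setminus Y|}=\begin{cases}1&\text{if }T=S,\\0&\text{otherwise.}\end{cases} \tag{2}$$

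## 4 Partial Solutions and Related Notions

### 4.1 Indexes and optimal partial solutions

**Definition 4.** An *index* is a pair $(I,S)$ with $I\subseteq[m]$, $S\subseteq U$ and $|S|=s|I|$. A *partial solution* for $(I,S)$ is a set $P=\{(i,P_i)\mid i\in I\}$ such that the sets $P_i$ have size $s$ and partition $S$. Its cost is $\sum_{i\in I}c_i(P_i)$. For $J\subseteq I$, we write
$$P|_J=\{(i,P_i)\mid i\in J\}\qquad\text{and}\qquad P(J)=\bigcup_{i\in J}P_i.$$

We need to break ties consistently. Fix an order on $U$, and order its $s$-element subsets lexicographically. Two partial solutions for the same index are compared first by cost, and then by their sets in the smallest slot in which they differ. This is a total order, and we denote its minimum by $\operatorname{opt}(I,S)$.

**Lemma 5.** *If $P=\operatorname{opt}(I,S)$ and $J\subseteq I$, then $P|_J=\operatorname{opt}(J,P(J))$.*

*Proof.* Suppose that a partial solution $Q$ for $(J,P(J))$ precedes $P|_J$. Then $P'=Q\cup P|_{I\setminus J}$ is a partial solution for $(I,S)$. The pairs $(P',P)$ and $(Q,P|_J)$ have the same difference in cost and differ in the same slots. So $P'$ precedes $P$, a contradiction. ∎

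The next lemma is the algorithm of [8] in our notation.

**Lemma 6.** *Given an index $(I,S)$, we can compute $\operatorname{opt}(I,S)$ in time $4^{|S|}\Gamma$ and small space.*

*Proof.* The case $|I|\le1$ is trivial. Otherwise, fix a partition $I=I_1\sqcup I_2$ into parts whose sizes differ by at most one. For every partition $S=S_1\sqcup S_2$ with $|S_1|=s|I_1|$, recursively compute $\operatorname{opt}(I_1,S_1)\cup\operatorname{opt}(I_2,S_2)$, and keep the best result. This is correct by Lemma 5.

The recursion has depth $O(\log N)$, and a call at depth $j$ has at most $|S|/2^j+s$ elements. Multiplying the branching factors gives at most $2^{2|S|+O(s\log N)}$ calls. ∎

### 4.2 Fingerprints and lists

**Definition 7.** Let $(J,W)$ be an index with $|J|=4r$, where $r\ge1$. We define
$$\mathcal O(J,W)=\{\operatorname{opt}(I,S)\mid I\subseteq J,\ |I|=r,\ S\subseteq W,\ |S|=rs\}.$$
For a set $F$ of pairs $(i,X)$, let $e(F)$ be the number of members of $\mathcal O(J,W)$ that contain $F$. We call $F$ a *fingerprint* for $(J,W)$ if $e(F)\ge1$. Its *list* for a slot $i\in J$ is
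$$L_i(F)=\bigl\{X\subseteq W \;\big|\; |X|=s\ \text{ and }\ e(F\cup\{(i,X)\})\ge e(F)/\Lambda\bigr\}.$$

**Lemma 8 (Container lemma).** *Let $(J,W)$ be as in Definition 7, and let $P=\operatorname{opt}(J,W)$.*

1. *Every list of every fingerprint has at most $\Lambda$ members.*
2. *The lists of a given fingerprint can be computed in time $2^{21rs/4}\Gamma$ and small space.*
3. *There is a set $R_0\subseteq J$ with $|R_0|<r$ such that $F=P|_{R_0}$ is a fingerprint and $P_i\in L_i(F)$ for all $i\in J\setminus R_0$.*

*Proof.* A member of $\mathcal O(J,W)$ contains at most one pair with slot $i$. Therefore $\sum_X e(F\cup\{(i,X)\})\le e(F)$. Since $e(F)>0$, the first statement follows.

Distinct indexes give distinct members of $\mathcal O(J,W)$, and by (1) there are at most $\Lambda^r$ relevant indexes. To evaluate $e$ at one argument, we go through these indexes, apply Lemma 6 to each, and maintain a counter. This takes time $\Lambda^r4^{rs}\Gamma=2^{21rs/4}\Gamma$. At most $mN^s+1$ evaluations determine all the lists, and the lists fit in small space by the first statement. This proves the second statement.

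For the third statement, Lemma 5 shows that $P|_R\in\mathcal O(J,W)$ for every $R\subseteq J$ of size $r$. Consequently,
$$e(P|_R)\ge1\qquad\text{for all }R\subseteq J\text{ with }|R|\le r. \tag{3}$$
Start with $R_0=\emptyset$. While $|R_0|<r$ and some $i\in J\setminus R_0$ satisfies $P_i\notin L_i(P|_{R_0})$, add one such $i$ to $R_0$. Initially $e(P|_{R_0})\le\Lambda^r$, and each addition divides this number by more than $\Lambda$. After $r$ additions it would be smaller than $1$, contradicting (3). So the process stops with $|R_0|<r$, and then $R_0$ has the required property. ∎

## 5 Counting Equalities

Throughout this section, each slot $i$ under consideration has a stored list $L_i$ of at most $\Lambda$ sets of size $s$. A partial solution $P$ is *compatible* with the lists if $P_i\in L_i$ for all of its slots. We denote by $\operatorname{cnt}(I,S)$ the number of compatible partial solutions for $(I,S)$. In particular, $\operatorname{cnt}(\emptyset,\emptyset)=1$. Costs play no role in this section.

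### 5.1 Join equality

**Lemma 9.** *For every index $(I,S)$,*
$$\operatorname{cnt}(I,S)=\sum_{Y\subseteq S}(-1)^{|S\setminus Y|}\prod_{i\in I}\bigl|\{X\in L_i\mid X\subseteq Y\}\bigr|.$$
*In particular, $\operatorname{cnt}(I,S)$ can be computed in time $2^{|S|}\Gamma$ and small space.*

*Proof.* Expand the products and apply (2). The right-hand side then counts the tuples $(X_i)_{i\in I}$ with $X_i\in L_i$ and $\bigcup_iX_i=S$. Such a tuple uses every element of $S$ at least once. Since $\sum_i|X_i|=s|I|=|S|$, it uses every element exactly once. The sum can be evaluated term by term with integers of $N^{O(1)}$ bits. ∎

### 5.2 Heavy splits

Let $(I,S)$ be an index and let $I=I_1\sqcup I_2$. A *split* of $S$ for $(I_1,I_2)$ is a partition $S=S_1\sqcup S_2$ with $|S_1|=s|I_1|$. Its *mass* is $\operatorname{cnt}(I_1,S_1)\cdot\operatorname{cnt}(I_2,S_2)$. This is the number of compatible partial solutions $P$ for $(I,S)$ with $P(I_1)=S_1$, so the masses sum to $\operatorname{cnt}(I,S)$.

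**Lemma 10.** *Suppose that $|I_1|,|I_2|\le|I|/2+1$. Let $0\le g\le b$ be integers with $b=O(N)$ and $\operatorname{cnt}(I,S)\le2^b$. Then at most $2^{\min(g,|S|)}$ splits have mass at least $2^{b-g}$. They can be generated one after another in small space and total time*
$$2^{|S|+\min(g,\,|S|/2)}\,\Gamma.$$

*Proof.* There are at most $2^{|S|}$ splits, and their masses sum to at most $2^b$. This gives the first claim.

If $g\ge|S|/2$, we try all splits. Both sides of a split have at most $|S|/2+s$ elements, so Lemma 9 gives its mass in time $2^{|S|/2}\Gamma$.

If $g<|S|/2$, we assign the elements of $S$ to the two sides in a fixed order, by depth-first search. A node of the search is a partition $T_1\sqcup T_2$ of a prefix of $S$. Its *value* is the number of compatible partial solutions $P$ for $(I,S)$ with $T_1\subseteq P(I_1)$ and $T_2\subseteq P(I_2)$. To compute the value, we omit the sets meeting $T_2$ from the lists of $I_1$, omit the sets meeting $T_1$ from the lists of $I_2$, and apply Lemma 9.

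We abandon every node of value less than $2^{b-g}$. Values do not increase along a branch, so the surviving leaves are exactly the required splits. The values at any fixed depth sum to at most $2^b$, so at most $2^g$ nodes survive at that depth. Hence we compute $O((|S|+1)2^g)$ values, each in time $2^{|S|}\Gamma$. ∎

### 5.3 Balancing the counts

A split of small mass bounds only the product of two counts. We need to bound both factors, and we achieve this by choosing $I_1$ and $I_2$ carefully and setting one slot aside.

**Definition 11.** A *bisection* of a nonempty set $I$ is a triple $(I_1,I_2,i)$ such that $I=I_1\sqcup I_2$, $i\in I$, and $|I_h\setminus\{i\}|\le|I|/2$ for $h=1,2$.

**Lemma 12.** *Let $P$ be a compatible partial solution for $(I,S)$, where $I\neq\emptyset$. For $K\subseteq I$, put $z(K)=\operatorname{cnt}(K,P(K))$. Then $I$ has a bisection $(I_1,I_2,i)$ such that*
$$z(I_h\setminus\{i\})^2\le z(I_1)\,z(I_2)\qquad\text{for }h=1,2.$$

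*Proof.* First, $z$ is monotone. Indeed, for $K\subseteq K'$, adding $P|_{K'\setminus K}$ maps the partial solutions counted by $z(K)$ injectively to those counted by $z(K')$.

Write $I=C\sqcup D$ with $|C|=\lceil|I|/2\rceil$. We transform the ordered partition $(C,D)$ into $(D,C)$ in $|I|$ moves. Each move transfers to the other side one slot that has not been moved yet, and the slots are taken alternately from $C$ and $D$, starting with $C$. In every move, if we disregard the moving slot, both sides have size at most $|I|/2$.

The difference between the $z$-values of the first and the second side takes opposite values at the two ends of this sequence. Hence some move connects, in one direction or the other, two partitions $(A_1,A_2)$ and $(B_1,B_2)$ with
$$z(A_1)\le z(A_2)\qquad\text{and}\qquad z(B_2)\le z(B_1).$$
Let $i$ be the moving slot, and put $K_h=A_h\setminus\{i\}=B_h\setminus\{i\}$. By monotonicity,
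$$z(K_1)^2\le z(A_1)^2\le z(A_1)z(A_2)\qquad\text{and}\qquad z(K_2)^2\le z(B_2)^2\le z(B_1)z(B_2).$$
We take for $(I_1,I_2)$ whichever of the two partitions has the larger product. ∎

## 6 The Algorithm

### 6.1 Optimizing with short lists

We keep the lists and the notation of Section 5. The following procedure takes an index $(I,S)$ and an integer *budget* $b\ge0$. It returns a partial solution for $(I,S)$, or it fails.

> **Solve$(I,S,b)$**
>
> 1. If $I=\emptyset$, return the empty partial solution. If $\operatorname{cnt}(I,S)>2^b$, fail.
> 2. For every bisection $(I_1,I_2,i)$ of $I$ and every $g\in\{0,\dots,b\}$, generate the splits $S=S_1\sqcup S_2$ of mass at least $2^{b-g}$, using Lemma 10.
> 3. For each such split, consider the side $h$ with $i\in I_h$. For every $s$-element set $X\subseteq S_h$, call
> $$\textbf{Solve}(I_1\setminus\{i\},\,S_1\setminus X,\,b')\quad\text{and}\quad\textbf{Solve}(I_2\setminus\{i\},\,S_2\setminus X,\,b'),$$
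> where $b'=\lfloor(b-g)/2\rfloor+1$. If both calls succeed, their outputs together with $(i,X)$ form a candidate.
> 4. Return the best candidate, or fail if there is none.

**Lemma 13.** *If $P=\operatorname{opt}(I,S)$ is compatible and $\operatorname{cnt}(I,S)\le2^b$, then* Solve$(I,S,b)$ *returns $P$.*

*Proof.* We use induction on $|I|$; the case $I=\emptyset$ is clear. Every candidate is a partial solution for $(I,S)$, so it suffices to show that $P$ is a candidate.

Take the bisection given by Lemma 12, and let $S_h=P(I_h)$ for $h=1,2$. The mass $\mu=z(I_1)z(I_2)$ of this split satisfies $1\le\mu\le2^b$. So $g=b-\lfloor\log\mu\rfloor$ lies in $\{0,\dots,b\}$, and
$$2^{b-g}\le\mu<2^{b-g+1}.$$
Thus the split is generated for this value of $g$.

For $X=P_i$, the two recursive calls have the indexes $(K_h,P(K_h))$, where $K_h=I_h\setminus\{i\}$. By Lemma 5 their optima are the restrictions $P|_{K_h}$, which are compatible. By Lemma 12 their counts are at most $\sqrt\mu<2^{(b-g+1)/2}\le2^{b'}$. By induction, the calls return $P|_{K_1}$ and $P|_{K_2}$. ∎

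**Lemma 14.** *Let $(I,S)$ be an index with $|S|=\sigma$. Then* Solve$(I,S,13\sigma/4)$ *runs in time $2^{61\sigma/32}\Gamma$ and small space, whether or not $\operatorname{opt}(I,S)$ is compatible.*

*Proof.* Let $k=|I|$. A call at depth $d$ has at most $k/2^d$ slots and at most $\sigma/2^d$ elements. We charge calls without slots to their parents, so we only consider depths $d$ with $2^d\le k$. All budgets are $O(N)$. Each level of the recursion stores its loop variables, its best candidate, and the state of the generator from Lemma 10. This proves the space bound.

For the time bound, fix a depth $d$ and the values $g_0,\dots,g_d$ that $g$ takes at depths $0,\dots,d$. There are $N^{O(\log N)}$ such choices, so it suffices to bound the work done at depth $d$ for one of them.

The choice determines the budgets $b_0,\dots,b_d$. They satisfy $b_0=13\sigma/4$ and
$$2^{j+1}b_{j+1}\le2^jb_j-2^jg_j+2^{j+1}.$$
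Summing over $j<d$, and using $g_d\le b_d$ and $2^d\le k$, we obtain
$$\sum_{j=0}^d2^jg_j\le\frac{13\sigma}4+2k. \tag{4}$$

Put $x_j=\min(g_j,\sigma/2^j)$. A call at depth $j$ tries at most $k\,2^{k/2^j}$ bisections. For each of them it tries at most $2^{x_j}$ splits, by Lemma 10, and at most $N^s$ sets $X$ per split. Over all levels, the choices of bisections and of sets $X$ contribute a factor $2^{2k}N^{O(s\log N)}\le\Gamma$. So our choice accounts for at most $2^{x_0+\dots+x_{d-1}}\Gamma$ calls at depth $d$. By Lemmas 9 and 10, their non-recursive work is at most $2^E\Gamma$, where
$$E=\sum_{j<d}x_j+\frac{\sigma}{2^d}+\min\Bigl(g_d,\frac{\sigma}{2^{d+1}}\Bigr).$$

If $d\le2$, then the bounds $x_j\le\sigma/2^j$ give
$$E\le(2-2^{-d-1})\,\sigma\le\frac{15\sigma}8.$$

If $d\ge3$, then $E\le\sigma/8+\sum_{j\le d}x_j$. Since $2^j/8\ge1$ for $j\ge3$, inequality (4) yields
$$\sum_{j\le d}x_j\ \le\ \sum_{j\le2}\Bigl(1-\frac{2^j}8\Bigr)x_j+\frac18\sum_{j\le d}2^jx_j\ \le\ \Bigl(\frac78+\frac38+\frac18\Bigr)\sigma+\frac{13\sigma}{32}+\frac k4.$$

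In both cases $E\le61\sigma/32+k/4$, and the factor $2^{k/4}$ is absorbed by $\Gamma$. ∎

### 6.2 Wrapping up the algorithm

*Proof of Theorem 2.* Let $r=\lfloor64m/375\rfloor$, so that $4r\le m$. If $r=0$, then $N\le5s$ and Lemma 6 already runs in time $\Gamma$. Otherwise we proceed as follows.

> 1. Go through all partitions $[m]=I_A\sqcup I_B$ and $U=A\sqcup B$ with $|I_B|=3r$ and $|B|=3rs$. For each, compute $Q=\operatorname{opt}(I_A,A)$ by Lemma 6.
> 2. Go through all sets $R_0\subseteq R\subseteq I_A$ with $|R|=r$. Put
> $$J=I_B\cup R,\qquad W=B\cup Q(R),\qquad F=Q|_{R_0}.$$
> Compute and store the lists $L_i(F)$, $i\in I_B$, with respect to $(J,W)$.
> 3. With these lists, run Solve$(I_B,B,13|B|/4)$. If it succeeds, its output together with $Q$ is a candidate.
> 4. Output the best candidate.

Step 2 is well defined. By Lemma 5, $Q|_R$ belongs to $\mathcal O(J,W)$, so $F$ is a fingerprint for $(J,W)$. By Lemma 8(1), its lists have at most $\Lambda$ members each.

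**Correctness.** Every candidate is a solution of the instance. We show that $Z=\operatorname{opt}([m],U)$ is a candidate.

Fix any set $J$ of $4r$ slots and put $W=Z(J)$. By Lemma 5, $Z|_J=\operatorname{opt}(J,W)$. Let $R_0$ be given by Lemma 8(3), and extend it to a set $R\subseteq J$ of size $r$. Consider the iteration of Step 1 with $I_B=J\setminus R$ and $B=Z(I_B)$. In this iteration $Q=Z|_{I_A}$, again by Lemma 5.

When Step 2 selects our sets $R_0$ and $R$, it recovers exactly the index $(J,W)$ and the fingerprint $Z|_{R_0}$. Hence $Z|_{I_B}=\operatorname{opt}(I_B,B)$ is compatible with the computed lists. Moreover, $\operatorname{cnt}(I_B,B)\le\Lambda^{|I_B|}=2^{13|B|/4}$. By Lemma 13, Step 3 returns $Z|_{I_B}$, so $Z$ is a candidate.

**Time complexity.** The choice of $r$ gives
$$|A|\le0.488N+3s,\qquad |B|\le0.512N,\qquad \frac{21rs}4\le0.896N.$$
Step 1 has at most $2^{m+N}$ iterations, and for each of them Step 2 has at most $3^m$ iterations. By Lemmas 6, 8(2) and 14, the total time is at most
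$$2^N\Bigl(4^{|A|}+2^{21rs/4}+2^{61|B|/32}\Bigr)\Gamma\ \le\ 2^N\bigl(2^{0.976N}+2^{0.896N}+2^{0.976N}\bigr)\Gamma,$$
which is $2^{1.976N}\Gamma$.

**Space complexity.** At any time we keep the loop variables, $Q$, the best candidate, and one collection of lists. All subroutines use small space. ∎

## 7 Problems Captured by Slot Partition

### 7.1 Tours

We prove Theorem 3 in a more general form. For each position $j\in[n]$, we are given a matrix $w_j$ of weights on ordered pairs of cities. We seek an ordering $\pi_1,\dots,\pi_n$ of the cities that minimizes
$$\sum_{j=1}^nw_j(\pi_j,\pi_{j+1}),\qquad\text{where }\pi_{n+1}=\pi_1. \tag{5}$$
TSP is the case in which all $w_j$ are equal. Minimum Latency is the case $w_j=(n-j)w$. Missing arcs and a prescribed first city can be enforced by sufficiently large weights.

*Proof of Theorem 3.* Let $s=4\lceil125\log n\rceil$ and $m=\lfloor(n-1)/(s+1)\rfloor$. We may assume that $n$ is large enough that $s\ge700$ and $m\ge1$.

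Mark the positions $1+i(s+1)$ for $i=0,\dots,m$, and also all positions after the last of these. At most $m+1+s$ positions are marked. The unmarked positions form $m$ runs of length $s$, each lying between two marked positions.

We go through all injective assignments of cities to the marked positions. Since $m\le n/(500\log n)$, their number is at most
$$n^{m+1+s}\le2^{0.002n+o(n)}.$$
Fix one assignment, and let $U$ be the set of the $ms$ remaining cities. For an $s$-element set $X\subseteq U$, let $c_i(X)$ be the minimum, over all orderings of $X$ along the $i$-th run, of the sum of the $s+1$ terms of (5) that involve this run. We can compute it in polynomial space by trying all $s!=2^{o(n)}$ orderings.

Every term of (5) involves at most one run, and the terms that involve none are fixed by the assignment. So an optimal solution of this Slot Partition instance gives a best ordering that extends the assignment. We find it by Theorem 2, and we keep the best ordering over all assignments.

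Here $N\le n$ and $m+s\log^2N=o(n)$. The total time is therefore $O^*(2^{1.978n+o(n)})$, which is $O^*(3.94^n)$ because $\log3.94>1.9781$. The space is polynomial because $2^{13s/4}=O(n^{1625})$. ∎

### 7.2 Set covers

In Weighted Set Cover, we are given $M$ subsets of an $n$-element universe, with nonnegative weights. We seek a subfamily of minimum weight that covers the universe.

**Corollary 15.** *If $M\le n^{O(1)}$, then Weighted Set Cover can be solved deterministically in time $O^*(3.94^n)$ and polynomial space.*

*Proof.* We may assume that a cover exists and that $n\ge3$. Let $s=4\lceil125\log(M+n)\rceil$ and $m=\lceil n/s\rceil$. Pad the universe to size $ms$ with dummy elements, which need not be covered.

We go through all subfamilies $\mathcal G$ with at most $m-1$ members. There are at most $(M+1)^{m-1}\le2^{0.002n}$ of them. For every slot $i$, let $c_i(X)$ be the minimum weight needed to cover those non-dummy elements of $X$ that $\mathcal G$ leaves uncovered. Dynamic programming over the subsets of $X$ computes it in polynomial time. We apply Theorem 2 and add the weight of $\mathcal G$. Every value obtained in this way is at least the weight of some cover, which we can recover from the partition.

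Conversely, take an optimal cover and assign each element to one member that contains it. Order the universe so that the elements assigned to the same member are consecutive, with the dummy elements last. Cut this order into $m$ blocks of size $s$. At most $m-1$ members have assigned elements in more than one block; let $\mathcal G$ consist of these. Every other member is needed in at most one block. So for this $\mathcal G$, the value we obtain is at most the optimum.

The time and space bounds follow as in the proof of Theorem 3. ∎

## 8 Conclusions

We have shown that the base $4$ of divide and conquer is not optimal for TSP in polynomial space. The algorithm touches the weights only through additions and comparisons, so it also applies to real weights in the comparison-addition model. We chose the constants to keep the calculations short, and we did not optimize them.

Woeginger's question about time $O^*(2^n)$ remains open. Our algorithm spends a factor of $2^n$ on its first split, before any lists are available. Getting close to base $2$ along these lines would require a cheaper source of fingerprints.

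A second question concerns the degree of the space bound. Segments must have length $C\log n$ for a large constant $C$, so that guessing their endpoints in order is affordable, and the lists then have size $n^{O(C)}$. Is a base below $4$ possible with, say, quadratic space?

Finally, we rely on the fact that the cost of a segment does not depend on which cities were visited before it. This fails for ordering problems such as Directed Feedback Arc Set and Optimal Linear Arrangement, which divide and conquer also solves in time $4^{n+o(n)}$. Is there a container lemma for them?
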